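\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\diag}{diag}

\title{Nearly Optimal Point Selection, $k$-Sets, and\\ $k$ Nearest Neighbors under General Distance Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many different answers a $k$ nearest neighbors query can have. For $n$ sites in $\R^d$ whose distance functions are continuous and semialgebraic of constant complexity, we prove a bound of $O(n^{d+1-1/(d+2)+\eps})$ for every $k$. To our knowledge, no $o(n^{d+1})$ bound was known in this generality for any $d\ge2$. For affine functions the question is the classical \emph{$k$-set problem}, and we prove that $n$ points in $\R^D$ have $O(n^{D-1/D+\eps})$ $k$-sets. The saving $1/D$ in the exponent replaces Sharir's $1/18$ for $D=4$ and Rubin's saving of about $1/D^5$ for $D\ge5$.

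Both bounds come from a new selection technique, which also determines the exponent of the \emph{second selection lemma} in every dimension. Among any $\rho n^{d+1}$ simplices spanned by $n$ points in $\R^d$, some $\Omega(\rho^{d+1+\eps}n^{d+1})$ share a point, and a construction shows that $d+1$ cannot be replaced by a smaller number.
\end{abstract}

\section{Introduction}

The order-$k$ Voronoi diagram, introduced by Shamos and Hoey (1975)~\cite{SH}, groups the points of space by their $k$ nearest sites, and so lists every possible answer to a $k$ nearest neighbors query. Represent $n$ sites by the set $F$ of their distance functions on $\R^d$. Call a $k$-element subset of $F$ a \emph{$k$ nearest set} if, at some point, each of its functions is strictly smaller than all the remaining ones. Let $N_k(F)$ be the number of these sets. For points in the Euclidean plane, $N_k(F)=O(k(n-k))$~\cite{Lee}, and this extends to abstract Voronoi diagrams~\cite{BCK}. In higher dimensions, and for general distance functions already in the plane, much less is known.

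The graphs of the functions form an arrangement in $\R^{d+1}$. The \emph{level} of a point is the number of graphs strictly below it, and bounding $N_k(F)$ amounts to counting the vertices of one level. Random sampling~\cite{CS} and shallow cuttings~\cite{Mat,AES} handle the first $k$ levels \emph{together}. Liu~\cite{Liu} built linear-size shallow cuttings for general planar distance functions with linear-size lower envelopes, and used them to answer queries in $O(\log n+k)$ time; see~\cite{Liu26,AEzS} for later developments. These tools do not distinguish one level from its neighbors. For $k=n/2$, they leave open whether a single level can contain a constant fraction of all the $O(n^{d+1})$ vertices.

\subparagraph{$k$-Sets.}
A \emph{$k$-set} of a point set in $\R^D$ is a $k$-element subset that a hyperplane strictly separates from the other points. By duality, counting $k$-sets is the above problem for affine functions of $d=D-1$ variables. It goes back to Lov\'asz~\cite{Lov}. Dey~\cite{Dey} proved a bound of $O(n^{4/3})$ for $D=2$, and Sharir, Smorodinsky and Tardos~\cite{SST} proved $O(n^{5/2})$ for $D=3$. The best bounds we know of in higher dimensions are Sharir's $O(n^{4-1/18})$ for $D=4$~\cite{Sha} and Rubin's $O(n^{D-1/(D(D-1)^4+D(D-1))+\eps})$ for $D\ge5$~\cite{Rub}. T\'oth~\cite{Toth} gave a lower bound of $n^{D-1}e^{\Omega(\sqrt{\log n})}$.

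\subparagraph{Point Selection.}
The \emph{second selection lemma} says that among any $\rho n^{d+1}$ simplices spanned by $n$ points in $\R^d$, some $\Omega(\rho^sn^{d+1})$ share a point, where $s$ depends only on $d$. Combined with a lemma of Lov\'asz, it gives $O(n^{d+1-1/s})$ $k$-sets in $\R^{d+1}$. This approach is due to B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL}. Alon et~al.~\cite{ABFK} proved the lemma in all dimensions, with $s$ exponential in $d$, using the colored Tverberg theorem~\cite{ZV}. Rubin~\cite{Rub} lowered $s$ to $(d^4+d)(d+1)+\eps$. In the plane, $s=3$ works up to logarithmic factors~\cite{ACE,NS}, while the constructions of~\cite{Epp,BMN} only force $s\ge2$.

\subparagraph{Generalization.}
Levels of curves in the plane can be bounded by cutting the curves into pseudo-segments~\cite{Chan03,SZ}. In $\R^3$, Chan~\cite{Chan12} proved a bound of $O(n^{2.997})$ for special families of surfaces, such as pseudo-planes. We know of no subcubic bound for general semialgebraic surfaces in $\R^3$, nor of a nontrivial bound in higher dimensions.

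\subsection{Our Contributions}

\subparagraph{Point Selection.}
We prove the second selection lemma for every $s>d+1$ (Theorem~\ref{thm:select}) and show that it fails for every $s<d+1$ (Theorem~\ref{thm:lower}). It follows that $n$ points in $\R^D$ have $O(n^{D-1/D+\eps})$ $k$-sets (Theorem~\ref{thm:ksets}), which improves the bounds above for every $D\ge4$.

The proof looks for boundedly many points that pierce all the simplices, apart from those left to a few small subproblems. We partition the space of hyperplanes into $O(r^d)$ cells, each in conflict with an $O(1/r)$ fraction of the points. A simplex whose $d+1$ vertices conflict with a common cell goes to that cell's subproblem. The other simplices fall into boundedly many classes, and within a class their vertices are separated by fixed hyperplanes. The obstacle is that simplices in one class need not share a point. We show that a common point can be found from a suitable rescaling of coordinates, and that \emph{finding the rescaling is another separation problem of the same kind}. Two rounds of separation therefore suffice, and the second round costs nothing in the exponent.

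\subparagraph{$k$ Nearest Neighbors.}
The technique also works when the points move, as the normals of curved surfaces do. We obtain $N_k(F)=O(n^{d+1-1/(d+2)+\eps})$ for all continuous semialgebraic functions of constant complexity (Theorem~\ref{thm:general}). The exponent does not depend on the degrees. In Liu's planar setting, his shallow cuttings then give $O(nk^{7/4+\eps})$ (Corollary~\ref{cor:planar}). Table~\ref{tb:results} compares the bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Problem & Old bound & New bound\\
\hline\hline
Selection exponent, $d=2$ & between $2$ and $3$ & $3$\\
Selection exponent, $d\ge3$ & at most $(d^4+d)(d+1)$ & $d+1$\\
\hline
$k$-sets in $\R^4$ & $n^{4-1/18}$ & $n^{4-1/4+\eps}$\\
$k$-sets in $\R^D$, $D\ge5$ & $n^{D-\Theta(1/D^5)}$ & $n^{D-1/D+\eps}$\\
\hline
$N_k$, general functions, $d\ge2$ & $n^{d+1}$ & $n^{d+1-1/(d+2)+\eps}$\\
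$N_k$, setting of \cite{Liu}, $k\ge27\log n$ & $nk^2$ & $nk^{7/4+\eps}$\\
\hline
\end{tabular}
\caption{Comparison of bounds. The selection exponent is the infimum of the admissible $s$.}\label{tb:results}
\end{table}

Several ingredients are borrowed. We use Guth's partitioning theorem~\cite{Guth} with constant degree, in the manner of Solymosi and Tao~\cite{ST}. The distinction between separated families and families whose simplices share a point appears in work of B\'ar\'any and Kalai~\cite{BK} and is central to~\cite{Rub}. Partitioning a space that has extra coordinates for slopes was used for plane curves in~\cite{SZ}. Exponentially spaced points were used for lower bounds in~\cite{BMN}.

Section~\ref{sec:pierce} develops the linear algebra, and Section~\ref{sec:technique} the selection technique. Section~\ref{sec:select} treats point selection, Section~\ref{sec:knn} treats $k$ nearest sets and $k$-sets, and Section~\ref{sec:end} concludes. Throughout, $d\ge1$ is fixed, $D=d+1$, the indices $i,j$ range over $\{0,\dots,d\}$, and $\eps>0$ is an arbitrary constant.

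\section{Piercing Vectors}\label{sec:pierce}

We identify an ordered basis $V=(v_0,\dots,v_d)$ of $\R^D$ with the matrix having these columns. A vector $y$ \emph{pierces} $V$ if all coordinates of $V^{-1}y$ are positive. A \emph{separator} of $V$ is a family $H=(h_\sigma)$ of vectors, indexed by $\sigma\in\{\pm1\}^D$, such that
\[
\sigma_j\ip{h_\sigma}{v_j}>0\qquad\text{for all $\sigma$ and $j$.}
\]
We first obtain separators from coverings of the sphere. Then we obtain a piercing vector from two separators and a bounded amount of further information.

\subsection{Coverings Yield Separators}

Consider finitely many compact subsets of the unit sphere $\Sph^d\subset\R^D$, each with a \emph{label} $(j,\eta)$, where $\eta=\pm1$. Define
\begin{equation}\label{eq:omega}
\Omega_j=\{(w,t)\in\R^D\times\R : \eta(\ip{w}{h}-t)>0 \text{ for all $\eta$ and all $h$ in a set labeled $(j,\eta)$}\}.
\end{equation}
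Each $\Omega_j$ is open and convex. A \emph{choice} consists of one pair $(w_j,t_j)\in\Omega_j$ for each $j$. It is \emph{regular} if the equations $\ip{w_j}{h}=t_j$ have a unique common solution $h$, and this solution lies in the open unit ball.

\begin{lemma}\label{lem:cover}
If the labeled sets cover $\Sph^d$ and some choice is regular, then one family $H$ is a separator of $(w_0,\dots,w_d)$ for all choices.
\end{lemma}
\begin{proof}
Because the sets cover the sphere, no choice has a solution on the sphere. The regular choices form an open subset of $\prod_j\Omega_j$. This subset is also relatively closed. Indeed, if a choice is a limit of regular ones, it has a solution in the closed ball, and hence in the open ball. If that solution were not unique, a line of solutions would pass through it and meet the sphere. Since $\prod_j\Omega_j$ is connected, all choices are regular.

Let $W_j$ be the projection of $\Omega_j$ to the $w$-coordinates. These sets are open and convex, and any vectors $w_j\in W_j$, one for each $j$, form a basis. So for each $\sigma$, the open convex set $\mathrm{conv}(\bigcup_j\sigma_jW_j)$ avoids the origin. Let $h_\sigma$ have positive inner product with all its points.
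\end{proof}

\subsection{Separators Yield Piercing Vectors}

Let $E$ and $V$ be bases such that $E^{-1}V$ has a positive diagonal. Let $M(E,V)$ be obtained from $E^{-1}V$ by dividing each column by its diagonal entry. Note that column $j$ of $M(E,V)$ depends only on $E$ and $v_j$. We say that $E$ is \emph{adapted} to $V$ if $M(E,V)$ is defined and all its principal minors lie in $[D^{-D},D^D]$.

For a family $H$, let $\mathcal E(H)$ be the list of all $D\times D$ matrices in which each column is, up to sign, the cross product of $d$ members of $H$. The length of this list depends only on $d$.

\begin{lemma}\label{lem:adapted}
If $H$ is a separator of $V$, then some $E\in\mathcal E(H)$ is adapted to $V$.
\end{lemma}
\begin{proof}
Let $K_j=\{u:\sigma_j\ip{h_\sigma}{u}\ge0\text{ for all }\sigma\}$. This polyhedral cone contains $v_j$ in its interior. Take $u_j$ in the interior of $K_j$ for each $j$. Given a nonzero $\alpha\in\R^D$, pick $\sigma$ with $\sigma_j\alpha_j\ge0$ for all $j$. Then $\ip{h_\sigma}{\sum_j\alpha_ju_j}>0$. This has two consequences.

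First, the $u_j$ always form a basis. By connectedness and continuity, the determinant on $\prod_jK_j$ is everywhere zero or of the sign of $\det V$. Second, no nonzero vector is orthogonal to all the $h_\sigma$. So each $K_j$ is pointed, and its extreme rays are spanned by signed cross products of members of $H$.

By Carath\'eodory's theorem, $v_j=\sum_{a=0}^d\beta_{ja}e_{ja}$, where $\beta_{ja}\ge0$ and the $e_{ja}\in K_j$ are such cross products. For $\mathbf a=(a_0,\dots,a_d)$, put
\[
m(\mathbf a)=\det(e_{0a_0},\dots,e_{da_d})\prod_j\beta_{ja_j}.
\]
These numbers sum to $\det V$, and the nonzero ones have the same sign. Renumber so that $m(\mathbf 0)$ has the largest absolute value, and let $E=(e_{00},\dots,e_{d0})$. Then $E$ is a basis and every $\beta_{j0}$ is positive. By multilinearity, the principal minor of $E^{-1}V$ on an index set $J$ equals
\[
\Big(\prod_{j\in J}\beta_{j0}\Big)\sum_{\mathbf a:\ a_j=0\text{ for }j\notin J}\frac{m(\mathbf a)}{m(\mathbf 0)}.
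\]
The sum lies in $[1,D^{|J|}]$. In particular, the $j$th diagonal entry lies in $[\beta_{j0},D\beta_{j0}]$. Dividing the columns by these entries proves the lemma.
\end{proof}

Write $|M|$ for the matrix of absolute values of the entries of $M$.

\begin{lemma}\label{lem:radius}
There is a constant $\Gamma=\Gamma(d)$ with the following property. If all principal minors of a $D\times D$ matrix $M$ have absolute value at most $D^D$, then the spectral radius of $|M|$ is less than $\Gamma$.
\end{lemma}
\begin{proof}
Suppose that the spectral radius $\varrho$ tends to infinity along a sequence of such matrices. The spectral radius of a nonnegative matrix is attained by an irreducible principal submatrix. So we may assume that each $|M|$ is irreducible and that all have the same size. By the Perron--Frobenius theorem, conjugating $M$ by a positive diagonal matrix makes every row sum of $|M|$ equal to $\varrho$. This does not change the principal minors.

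A subsequence of $M/\varrho$ now converges to a matrix $M^*$ that has no zero row and whose principal minors all vanish. The directed graph of the nonzero entries of $M^*$ contains a cycle, possibly a loop. A shortest cycle has no chord. Hence the principal minor on its vertices is, up to sign, the product of its entries, which is nonzero. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:pierce}
There is a finite set $Y\subset\R^D$, depending only on $d$, with the following property. Let $E$ be adapted to $V$, and let $W=\Gamma\,\mathrm{Id}-|M(E,V)|$. Then $W$ is a basis. Moreover, if $\lambda$ has positive inner product with every column of $W$, then all coordinates of $\lambda$ are positive, and $E\diag(\lambda)^{-1}g$ pierces $V$ for some $g\in Y$.
\end{lemma}
\begin{proof}
Consider the matrices with entries in $[-\Gamma,\Gamma]$ and determinant at least $D^{-D}$. They form a compact set. Each is pierced by the sum of its columns, and being pierced by a given vector is an open condition. So a finite set $Y$ contains a piercing vector for each of them.

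Let $M=M(E,V)$. By Lemma~\ref{lem:radius}, $W^{-1}=\sum_{t\ge0}|M|^t/\Gamma^{t+1}$ exists, is nonnegative, and has a positive diagonal. Hence $\lambda^{\mathsf T}=(\lambda^{\mathsf T}W)W^{-1}$ is positive. The hypothesis on $\lambda$ reads $\sum_i\lambda_i|M_{ij}|<\Gamma\lambda_j$ for all $j$. Thus, with $L=\diag(\lambda)$, the matrix $LML^{-1}$ belongs to the compact set, and some $g\in Y$ pierces it. Finally, $V=EMS$ for a positive diagonal matrix $S$. So $V^{-1}EL^{-1}g=S^{-1}L^{-1}(LML^{-1})^{-1}g$ is positive.
\end{proof}

\section{Selection Technique}\label{sec:technique}

We first set up a configuration space that covers both fixed vectors and normals of surfaces. We then bound the number of configurations pierced by a single vector field. Finally, we reduce the count of all configurations to this bound.

\subsection{Configuration Space}\label{sub:config}

A semialgebraic set has \emph{complexity} at most $b$ if it is a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$. The complexity of a map is that of its graph. We use quantifier elimination, cylindrical decomposition and semialgebraic choice~\cite{BPR}. In each of them, the size and complexity of the output are bounded in terms of the complexity of the input and the dimension. We also use the following theorem.

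\begin{theorem}[Guth~\cite{Guth}; see \cite{AAEZ} for semialgebraic sets]\label{thm:guth}
Let $\Sigma$ be a finite family, with repetitions allowed, of semialgebraic sets in $\R^m$ of complexity at most $b$ and dimension at most $m-g$. For every $r\ge1$, there is a nonzero polynomial $P$ of degree at most $r$ such that each connected component of $\{P\ne0\}$ meets at most $c|\Sigma|/r^g$ members of $\Sigma$, where $c=c(m,b)$.
\end{theorem}

For every polynomial $P$ of degree $O(r)$ on $\R^m$, the set $\{P\neq0\}$ has $O(r^m)$ components~\cite{BPR}. We work in two settings, distinguished by a parameter $\kappa\in\{0,1\}$. The \emph{base space} is $\R^{\kappa D}$.

\subparagraph{Vector Setting ($\kappa=0$).}
The base space is a single point $p$. Each object $f$ of a finite set $F$ has a vector $v_f=v_f(p)\in\R^D$. We are given a nonempty set $X^*$ of \emph{configurations} $\Delta=(p;f_0,\dots,f_d)$, for each of which $(v_{f_0},\dots,v_{f_d})$ is a basis. Let $\Lambda$ be the largest number of configurations whose bases are pierced by one vector.

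An \emph{instance} $I$ consists of sets $A_0,\dots,A_d\subseteq F$. A configuration \emph{belongs to} $I$ if $f_j\in A_j$ for all $j$. Put $\Lambda(I)=\Lambda$.

\subparagraph{Surface Setting ($\kappa=1$).}
Here $F$ is a finite set of continuous functions $\R^d\to\R$ of complexity at most $b_0$. For $p=(x,z)\in\R^D$, let $v_f(p)=(-\nabla f(x),1)$ if $f$ is $C^1$ near $x$, and let $v_f(p)=0$ otherwise. We assume \emph{general position}: no $d+2$ graphs share a point, and whenever $d+1$ graphs share a point $p$, their vectors $v_f(p)$ form a basis. Such a point is a \emph{vertex}. It is an isolated common point of its graphs, so any $d+1$ graphs define $O(1)$ vertices. The set $X^*$ consists of all \emph{configurations} $\Delta=(p;f_0,\dots,f_d)$ formed by a vertex and an ordering of its functions.

An \emph{instance} $I$ consists of a set $F'\subseteq F$, an integer $k$, and sets $A_0,\dots,A_d\subseteq F'$. A configuration \emph{belongs to} $I$ if $f_j\in A_j$ for all $j$ and $p$ has level $k$ with respect to $F'$. Put $\Lambda(I)=|F'|^d$.

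\subparagraph{Sparse Sets.}
In both settings, fix a real number $s>D+\kappa$. Implied constants may depend on $d$, $s$ and $b_0$. For $X\subseteq X^*$, let $X(I)$ be the set of its configurations that belong to $I$. Put
\[
B(I)=\Lambda(I)^{1/s}\Big(\prod_j|A_j|\Big)^{1-1/s},
\]
and call $X$ \emph{$C$-sparse} if $|X(I)|\le C\,B(I)$ for every instance $I$. Subsets of sparse sets are sparse, and the constants add under unions. Since $|X(I)|=O(\prod_j|A_j|)$ always holds,
\begin{equation}\label{eq:min}
|X(I)|=O(\Lambda(I))\quad\text{implies}\quad |X(I)|=O(B(I)).
\end{equation}

A \emph{field} is a semialgebraic map from the base space to $\R^D$. A \emph{system} assigns a field $w_{j,f}$ to each index $j$ and each $f\in F$. For a configuration $\Delta$, write
\[
V(\Delta)=(v_{f_0}(p),\dots,v_{f_d}(p)),\qquad W(\Delta)=(w_{0,f_0}(p),\dots,w_{d,f_d}(p)).
\]
The goal of this section is the following theorem.

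\begin{theorem}\label{thm:sparse}
In both settings, $X^*$ is $O(1)$-sparse.
\end{theorem}

\subsection{One Field Pierces Few Configurations}

In the surface setting, let $G$ be a set of $d$ functions. Let $\gamma_G$ be the set of common points of their graphs at which the vectors $v_g(p)$, $g\in G$, are linearly independent. It is a $C^1$ curve of bounded complexity. The cross product $\tau_G(p)$ of these vectors is a continuous nonzero tangent vector of $\gamma_G$.

The next lemma adapts Lov\'asz's lemma~\cite{Lov,BFL} to surfaces.

\begin{lemma}\label{lem:lovasz}
Let $y$ be a field of complexity at most $b$. Every instance $I$ has $O_b(\Lambda(I))$ configurations $\Delta$ such that $y(p)$ pierces $V(\Delta)$.
\end{lemma}
\begin{proof}
In the vector setting this is the definition of $\Lambda$. In the surface setting, we count all vertices $p$ of $F'$ of level $k$ whose normals are pierced by $y(p)$.

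Let $u=(0,\dots,0,-1)$, and let $R(p)$ be the ray from $y(p)$ in direction $u$. Add a tiny generic constant vector to $y$. There are finitely many vertices, so pierced vertices remain pierced. Moreover, at every vertex, $y(p)$ now avoids the span of any $d$ of its normals, and $R(p)$ avoids the span of any $d-1$ of them.

For $p\in\gamma_G$, let $\omega_G(p)=\sgn\ip{\tau_G(p)}{u}$ if $R(p)$ meets the cone spanned by $\{v_g(p):g\in G\}$, and let $\omega_G(p)=0$ otherwise. Consider a vertex $p$ and the cone spanned by its $D$ normals. Their last coordinates equal $1$, so $R(p)$ eventually stays outside this cone. The number of exits of $R(p)$ minus the number of entries is therefore $1$ if $p$ is pierced, and $0$ otherwise. A crossing of the facet spanned by $G$, with remaining function $f$, is an exit exactly when $\ip{\tau_G}{u}$ and $\ip{\tau_G}{v_f}$ have opposite signs. So the number we want is
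\begin{equation}\label{eq:lovasz}
-\sum_{G\subseteq F',\ |G|=d}\ \ \sum_{p}\ \omega_G(p)\,\sgn\ip{\tau_G(p)}{v_f(p)},
\end{equation}
where $p$ runs over the vertices of $F'$ of level $k$ on $\gamma_G$, and $f\notin G$ is the remaining function at $p$.

Cut $\gamma_G$ into $O_b(1)$ points and open arcs on which $\omega_G$ is constant. Traverse an arc in direction $\tau_G$. The level changes only at vertices. At a vertex of level $k$, it changes from $k$ to $k+1$ if $\ip{\tau_G}{v_f}>0$, and from $k+1$ to $k$ otherwise. No other vertex makes either change. Thus the signs alternate along the arc, and the arc contributes at most $1$ to~\eqref{eq:lovasz}. The total is $O_b(|F'|^d)$, and each vertex gives $D!$ configurations.
\end{proof}

\begin{lemma}\label{lem:zero}
In the surface setting, a nonzero polynomial on $\R^D$ of degree at most $b$ vanishes at $O_b(|F'|^d)$ vertices of $F'$.
\end{lemma}
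\begin{proof}
Suppose it vanishes at a vertex $p$. Some partial derivative $\Pi$ of the polynomial, of order zero or more, satisfies $\Pi(p)=0$ and $\nabla\Pi(p)\ne0$. The tangents of the $D$ curves $\gamma_G$ through $p$ form a basis. So $p$ is an isolated point of $\gamma_G\cap\{\Pi=0\}$ for some $G$. There are $O_b(|F'|^d)$ pairs $(G,\Pi)$, and each has $O_b(1)$ isolated points.
\end{proof}

\subsection{Separated Configurations are Enough}

Fix a system $W$ and a set $X\subseteq X^*$. For a family $H=(h_\sigma)$ of $2^D$ fields, let $X_H$ be the set of $\Delta\in X$ such that $H(p)$ is a separator of $W(\Delta)$.

\begin{lemma}\label{lem:separate}
For every $b$ there is a constant $N=N(b,d,s,b_0)$ with the following property. Let $W$ be a system of fields of complexity at most $b$, such that $W(\Delta)$ is a basis for all $\Delta\in X$. Suppose that $C\ge1$ and that $X_H$ is $C$-sparse for every family $H$ of fields of complexity at most $N$. Then $X$ is $O_b(C)$-sparse.
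\end{lemma}
\begin{proof}
Let $C^*$ be the smallest number for which $X$ is $C^*$-sparse. It is finite because $X$ is finite. Fix an instance $I$. We will show that
\begin{equation}\label{eq:goal}
|X(I)|\le\big(O_b(C)+C^*/2\big)B(I).
\end{equation}
This gives $C^*\le O_b(C)+C^*/2$ and proves the lemma. We use an integer $r$, to be fixed in terms of $b,d,s,b_0$. The letter $c$ denotes constants that do not depend on $r$.

\emph{Step 1: the partition.}
We work in $\R^{\kappa D}\times\R^d$, with coordinates $(p,u)$. Let $\varphi:\R^d\to\Sph^d$ be the inverse stereographic projection. Let $\mu$ bound the number of cells in a cylindrical decomposition of this space for one polynomial of degree at most $(D+1)r$.

Choose a set $T$ of $4D\mu$ nonzero real numbers. Take them so small that, for all $\Delta\in X$ and all $t_0,\dots,t_d\in T$, the solution of the equations $\ip{w_{j,f_j}(p)}{h}=t_j$ lies in the open unit ball.

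Let $\Sigma_f$ be the graph of $f$ in the surface setting, and the whole base space in the vector setting. For $f\in A_j$ and $t\in T$, put
\[
Z(j,f,t)=\{(p,u)\in\Sigma_f\times\R^d:\ip{w_{j,f}(p)}{\varphi(u)}=t\}.
\]
Since $t\ne0$, each fiber over a point $p$ has dimension at most $d-1$. So $Z(j,f,t)$ has codimension at least $1+\kappa$, and its complexity is at most $c$.

For each $j$, apply Theorem~\ref{thm:guth} to the family of all $Z(j,f,t)$. In the surface setting, also apply it to the cylinders $\Sigma_f\times\R^d$, $f\in F'$. Let $P$ be the product of the resulting polynomials. The set $\{P\ne0\}$ has at most $cr^{\kappa D+d}$ components. Each component meets at most $c|A_j||T|/r^{1+\kappa}$ members of the $j$th family and, in the surface setting, at most $c|F'|/r$ cylinders.

\emph{Step 2: the subinstances.}
Draw $t_0,\dots,t_d$ from $T$ independently and uniformly. For each component $Q$, define an instance $I^Q$ with the sets
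\[
A_j^Q=\{f\in A_j:Z(j,f,t_j)\cap Q\ne\emptyset\}.
\]
In the surface setting, its set of functions $F^Q$ consists of those $f\in F'$ whose cylinders meet $Q$; note that $A_j^Q\subseteq F^Q$. Since $Q$ is connected, every other graph of $F'$ passes strictly below the whole projection of $Q$ to the base space, or strictly above it. The level of $I^Q$ is $k$ minus the number of those that pass below.

The sizes $|A_j^Q|$ are independent, with expectations at most $c|A_j|/r^{1+\kappa}$. Also $\Lambda(I^Q)\le cr^{-\kappa d}\Lambda(I)$. By Jensen's inequality,
\begin{equation}\label{eq:shrink}
\mathbf E\Big[\sum_QB(I^Q)\Big]\le c\,r^{\kappa D+d-\kappa d/s-(1+\kappa)D(1-1/s)}B(I)=c\,r^{-1+(D+\kappa)/s}B(I).
\end{equation}
As $s>D+\kappa$, we can fix $r$ so that the right side is at most $B(I)/4$.

\emph{Step 3: the separators.}
Take a cylindrical decomposition for $P$, with the base coordinates first, and keep the cells on which $P\neq0$. Each such cell $\xi$ lies in one component $Q$. Each fiber $\xi_p=\{u:(p,u)\in\xi\}$ is connected or empty.

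Consider any assignment of labels $(j,\eta)$ to these cells. For each $p$, it labels the closures of the sets $\varphi(\xi_p)$, and so defines sets $\Omega_j(p)$ by~\eqref{eq:omega}. By semialgebraic choice, there is a family $H$ of fields such that $H(p)$ is a separator for all choices from the $\Omega_j(p)$, whenever such a common separator exists. Let $\mathcal H$ contain one such family for each assignment. Then $|\mathcal H|\le(2D)^\mu$, and the complexity of the fields is bounded in terms of $r$ and $d$. Let $N$ be this bound. Note that $P$ and $\mathcal H$ do not depend on $t_0,\dots,t_d$.

\emph{Step 4: the count.}
By hypothesis, $O_b(C)B(I)$ configurations of $X(I)$ lie in $X_H$ for some $H\in\mathcal H$. Next consider those for which $P(p,\cdot)$ vanishes identically. They occur only in the surface setting. Lemma~\ref{lem:zero}, applied to a nonzero coefficient of $P$ as a polynomial in $u$, and~\eqref{eq:min} show that there are $O_b(B(I))$ of them. Let $X'$ be the rest of $X(I)$.

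We claim that each $\Delta\in X'$ belongs to some $I^Q$ with probability at least $1/2$. Write $w_j=w_{j,f_j}(p)$. For every cell $\xi$ with $\xi_p\ne\emptyset$, the values of $\ip{w_j}{\varphi(u)}$ for $u\in\xi_p$ form an interval, possibly a single point. With probability at least $1-D\cdot2\mu/|T|=1/2$, no $t_j$ is an endpoint of one of the intervals for $w_j$. Assume that this happens, and suppose that $\Delta$ belongs to no $I^Q$.

Let $\xi_p\ne\emptyset$, and let $Q$ be the component containing $\xi$. Then $p$ lies in the projection of $Q$. If $f_j\in A_j^Q$ held for all $j$, then $\Delta$ would belong to $I^Q$. So $Z(j,f_j,t_j)$ misses $Q$ for some $j$. Since $p\in\Sigma_{f_j}$, the number $t_j$ is not in the corresponding interval, and it is not an endpoint either. Hence $\ip{w_j}{h}-t_j$ has a constant nonzero sign $\eta$ on the closure of $\varphi(\xi_p)$. Give $\xi$ the label $(j,\eta)$, and label the cells with empty fibers arbitrarily.

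Since $P(p,\cdot)$ does not vanish identically, the labeled closures cover $\Sph^d$. The pairs $(w_j,t_j)$ form a choice, and it is regular by the definition of $T$. Lemma~\ref{lem:cover} now shows that $\Delta\in X_H$ for some $H\in\mathcal H$. This contradicts $\Delta\in X'$ and proves the claim.

By the claim and~\eqref{eq:shrink},
\[
|X'|\le2\,\mathbf E\Big[\sum_Q|X(I^Q)|\Big]\le2C^*\,\mathbf E\Big[\sum_QB(I^Q)\Big]\le\tfrac12C^*B(I).
\]
This proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Apply Lemma~\ref{lem:separate} to $X^*$ and the system $w_{j,f}=v_f$. It suffices to show that $X^*_H$ is $O(1)$-sparse for every family $H$ of bounded complexity.

By Lemma~\ref{lem:adapted}, $X^*_H$ is a union of $O(1)$ sets of the following kind. For a fixed position in the list $\mathcal E(H(p))$, the matrix $E(p)$ at this position is adapted to $V(\Delta)$ for all $\Delta$ in the set. Fix one such set $X$. The columns of $E$ are fields of bounded complexity.

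Column $j$ of $\Gamma\,\mathrm{Id}-|M(E(p),V(\Delta))|$ depends only on $j$, $f_j$ and $p$. It therefore defines a second system $W$ of bounded complexity, where we use the value $0$ wherever the expression is undefined. By Lemma~\ref{lem:pierce}, $W(\Delta)$ is a basis for all $\Delta\in X$. Apply Lemma~\ref{lem:separate} to $X$ and $W$. It now suffices to show that $X_{H'}$ is $O(1)$-sparse for every family $H'$ of bounded complexity.

Let $\lambda$ be the member of $H'$ with index $(+1,\dots,+1)$. For $g\in Y$, define the field $y_g(p)=E(p)\diag(\lambda(p))^{-1}g$, again with value $0$ where undefined. By Lemma~\ref{lem:pierce}, for every $\Delta\in X_{H'}$, one of the vectors $y_g(p)$ pierces $V(\Delta)$. These $O(1)$ fields have bounded complexity. Lemma~\ref{lem:lovasz} and~\eqref{eq:min} show that $X_{H'}$ is $O(1)$-sparse.
\end{proof}

\begin{remark}
The second application of Lemma~\ref{lem:separate} uses a degree $r$ that depends on the complexity produced by the first. This is harmless: each application only requires $s>D+\kappa$, and the complexities affect only the constants.
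\end{remark}

\section{Point Selection}\label{sec:select}

We first derive the selection lemma from the vector setting, and then show that its exponent is optimal.

\begin{theorem}\label{thm:select}
Among any $\rho n^{d+1}$ nondegenerate $d$-simplices spanned by $n$ points in $\R^d$, there are $\Omega(\rho^{d+1+\eps}n^{d+1})$ whose interiors share a point. The implied constant depends only on $d$ and $\eps$.
\end{theorem}
\begin{proof}
Give a point $a$ the vector $(a,1)$, and let $X^*$ contain one ordering of each simplex. Then $\Lambda$ is the largest number of interiors with a common point. Apply Theorem~\ref{thm:sparse} with $s=D+\eps$ to the instance in which every $A_j$ is the whole point set. It gives $\rho n^D=O(\Lambda^{1/s}n^{D(1-1/s)})$, that is, $\Lambda=\Omega(\rho^sn^D)$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and $n^{-1/d}\le\rho\le1/4$. There are $\Theta(n)$ points in general position in $\R^d$ and $\Theta(\rho n^{d+1})$ simplices spanned by them such that no point lies in more than $O(\rho^{d+1}n^{d+1})$ of the simplices.
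\end{theorem}
\begin{proof}
Let $K=2^{D+1}$ and $w=\lceil\rho n\rceil\le n/2$. Let $e_0,\dots,e_d$ be the standard basis of $\R^D$, with indices modulo $D$. Take the vectors $e_j+K^ae_{j+1}$ for all $j$ and all integers $a\in[-n,n]$. Rescaled to have coordinate sum $1$, they are distinct points of a $d$-dimensional affine space.

Choose one exponent $a_j$ for each $j$, and keep the resulting simplex if $-w\le\sum_ja_j\le-1$. There are $\Theta(wn^d)$ such simplices. Put $x_j=K^{a_j}$. The determinant of the chosen vectors is $1\pm\prod_jx_j\ne0$, so the simplices are nondegenerate.

Fix a nonzero vector $y$, and suppose it lies in the closed cone over one of the simplices. Then $y_j=\alpha_j+x_{j-1}\alpha_{j-1}$ for some $\alpha_j\ge0$. Color an index $j$ with $y_j>0$ \emph{red} if $\alpha_j\ge y_j/2$, and \emph{blue} otherwise. For such $j$, put $\theta_j=y_{j+1}/y_j$. If $j$ is red, then $x_j\le2\theta_j$. If $j+1$ is blue, then $y_j>0$ and $x_j\ge\theta_j/2$.

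Suppose that some red index $j$ is followed by a blue one. Then $x_j\in[\theta_j/2,2\theta_j]$, so $y$ determines $a_j$. This case accounts for $O(wn^{d-1})$ simplices. It always occurs if $y$ has a zero coordinate, because a maximal run of positive coordinates starts with a red index and ends with a blue one.

In the remaining case, all coordinates are positive, $\prod_j\theta_j=1$, and all indices have the same color. If they are blue, then $\prod_jx_j\ge2^{-D}>K^{-1}$, which is impossible. If they are red, then $x_j\le2\theta_j$ for all $j$. Together with $\prod_jx_j\ge K^{-w}$, this gives $x_j\ge K^{-w}2^{-d}\theta_j$. So each $a_j$ takes at most $w+1$ values.

In total, $y$ lies in $O(w^D+wn^{d-1})=O(\rho^Dn^D)$ cones, where we used $\rho^dn\ge1$. Closed simplices without a common point still have none after a small perturbation, so we may move the points into general position.
\end{proof}

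\section{$k$ Nearest Sets}\label{sec:knn}

We first reduce the counting of $k$ nearest sets to the counting of vertices. Then we apply Theorem~\ref{thm:sparse}, and finally we use shallow cuttings to make the bounds depend on $k$.

\subsection{Distance Functions and Levels}

Let $F$ be a set of $n$ continuous semialgebraic functions $\R^d\to\R$ of constant complexity. This includes the distances to points, segments, balls, or constant-size polytopes in any fixed semialgebraic norm, with additive or multiplicative weights. The sites need not be disjoint.

\begin{lemma}\label{lem:sets}
By adding a constant to each function of $F$, we can obtain a set $\tilde F$ in general position such that $N_k(F)=O(n^d+\nu)$ for all $k$. Here $\nu$ is the largest number of vertices of $\tilde F$ of one level.
\end{lemma}
\begin{proof}
Sufficiently small constants preserve all $k$ nearest sets. Generic constants give general position. To see this, consider $(f_1-f_0,\dots,f_m-f_0):\R^d\to\R^m$. For $m=d+1$, its image has measure zero. For $m=d$, its critical values have measure zero, and so does the image of the set where some $f_j$ is not locally $C^1$.

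So assume that $F$ is in general position and $0<k<n$. For a $k$ nearest set $S$, let $R_S$ be the open set where $\max_{f\in S}f<\min_{f\notin S}f$. Fix a closed box that meets every $R_S$. Let $x$ be the lexicographically smallest point in the closure of the intersection of $R_S$ with the box. If the maximum and the minimum have a common value $z$ at $x$, let $U$ be the set of functions with $f(x)=z$. Otherwise let $U=\emptyset$. Then $|U|\le d+1$, and $S$ is determined by $x$, $U$ and $U\cap S$.

If $|U|=d+1$, then $(x,z)$ is a vertex whose level is between $k-d$ and $k-1$. This accounts for $O(\nu)$ sets.

If $|U|\le d$, there are $O(n^d)$ possibilities for $U$ and $U\cap S$. Near $x$, the set $R_S$ is defined by the inequalities between $U\cap S$ and $U\setminus S$ alone. So $x$ is a local lexicographic minimum of a set of bounded complexity that depends only on $U$, $U\cap S$ and the box. The local lexicographic minima of such a set form a set of bounded complexity that contains no arc, so there are $O(1)$ of them.
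\end{proof}

\subsection{Structure Complexity}

\begin{theorem}\label{thm:general}
For $n$ continuous semialgebraic functions on $\R^d$ of constant complexity and for every $k$,
\[
N_k(F)=O\big(n^{d+1-\frac1{d+2}+\eps}\big).
\]
In general position, the same bound holds for the number of vertices of each level.
\end{theorem}
\begin{proof}
In general position, apply Theorem~\ref{thm:sparse} in the surface setting to the instance with $F'=A_0=\dots=A_d=F$. Each level has $O(n^{d/s}n^{D(1-1/s)})=O(n^{D-1/s})$ vertices, for every $s>d+2$. Lemma~\ref{lem:sets} completes the proof.
\end{proof}

For small $k$ we localize, following Agarwal et~al.~\cite{AACS}. Suppose that some connected cells cover the points of level $k$, up to a set with empty interior. Let $F_\xi$ be the set of functions whose graphs meet the cell $\xi$. For a $k$ nearest set $S$, the points strictly above the graphs of $S$ and strictly below all other graphs form a nonempty open set. This set meets some cell $\xi$. Then $S$ consists of the functions whose graphs miss $\xi$ and pass below it, together with a $k_\xi$ nearest set of $F_\xi$, where $k_\xi$ depends only on $\xi$. Hence
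\begin{equation}\label{eq:local}
N_k(F)\le\sum_\xi N_{k_\xi}(F_\xi).
\end{equation}

\begin{theorem}\label{thm:ksets}
For $D\ge2$ and $1\le k\le n$, a set of $n$ points in $\R^D$ has
\[
O\big(n^{\lfloor D/2\rfloor}k^{\lceil D/2\rceil-\frac1D+\eps}\big)=O\big(n^{D-\frac1D+\eps}\big)
\]
$k$-sets. The same bound holds for $N_k(F)$ when $F$ consists of $n$ affine functions on $\R^{D-1}$.
\end{theorem}
\begin{proof}
Consider affine functions in general position. Their normals $v_f$ are constant. Use them in the vector setting, with one configuration for each vertex of a given level. Lemma~\ref{lem:lovasz}, applied in the surface setting to constant fields, gives $\Lambda=O(n^d)$. By Theorem~\ref{thm:sparse}, the level has $O(n^{D-1/s})$ vertices for every $s>D$. Lemma~\ref{lem:sets} then gives $N_k(F)=O(n^{D-1/D+\eps})$ for all affine $F$ and all $k$.

By Matou\v sek's shallow cutting lemma~\cite{Mat}, the points of level at most $k$ are covered by $O((n/k)^{\lfloor D/2\rfloor})$ possibly unbounded simplices, each with an interior that meets $O(k)$ hyperplanes. Applying~\eqref{eq:local} to these interiors gives the stated bound for $N_k(F)$.

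Finally, map each point $(a,t)\in\R^d\times\R$ to the function $x\mapsto t-\ip{a}{x}$. A $k$-set can be cut off by a nonvertical hyperplane, so it is a $k$ nearest set of these functions or of their negatives.
\end{proof}

For a point set in general position, duality and the first paragraph of this proof also give $O(n^{D-1/D+\eps})$ halving hyperplanes. Using the functions $|a|^2-2\ip{a}{x}$, the theorem shows that the Euclidean order-$k$ Voronoi diagram of $n$ points in $\R^3$ has $O(n^2k^{7/4+\eps})$ regions.

\begin{corollary}\label{cor:planar}
Let $F$ be a set of $n$ planar distance functions as in~\cite[Section~3.1]{Liu}; in particular, the lower envelope of any $m$ of them has complexity $O(m)$. For $k\ge27\log_2n$, we have $N_k(F)=O(nk^{7/4+\eps})$.
\end{corollary}
\begin{proof}
Liu~\cite[Section~3]{Liu} proves that, for $3508\le r\le n/(27\log_2n)$, the points of level at most $n/r$ can be covered by $O(r)$ prisms, each meeting $O(n/r)$ graphs. Take $r=\lfloor n/k\rfloor$. By~\eqref{eq:local} and Theorem~\ref{thm:general}, $N_k(F)=O(n/k)\cdot O(k^{11/4+\eps})$. If $r<3508$, then $n=O(k)$, and Theorem~\ref{thm:general} applies directly.
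\end{proof}

\section{Concluding Remarks}\label{sec:end}

We have determined the exponent of the second selection lemma, improved the $k$-set bound in every dimension $D\ge4$, and extended the method to general distance functions. The $k$-set problem itself remains open. Our bounds are far from the lower bound of~\cite{Toth}, and for $D\le3$ the bounds of~\cite{Dey,SST} are stronger. By Theorem~\ref{thm:lower}, a saving larger than $1/D$ cannot come from a better general selection lemma alone; it would have to use more of the structure of a level.

Two smaller questions remain. One is whether the $\eps$ can be removed from Theorem~\ref{thm:select}. The other is whether surfaces admit the same saving $1/(d+1)$ as hyperplanes. The difference arises in~\eqref{eq:shrink}, where we pay for every component of the partition as if it met the level.

\end{document}
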